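\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\proj}{\mathcal P}
\newcommand{\WW}{\mathcal W}
\newcommand{\e}{\varepsilon}
\newcommand{\Ll}{\langle}
\newcommand{\Rr}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Exponential mixing of NSE with one Brownian motion]{Exponential mixing of the 3D stochastic Navier--Stokes equations driven by one localized Brownian motion}
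\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the torus, and in every smooth bounded domain with no-slip boundary, a single real Brownian motion suffices to make all Markov solutions of the 3D Navier--Stokes equations strong Feller and exponentially mixing in total variation. The profile of the noise is smooth, is independent of the viscosity, and can be supported in any prescribed ball.
\end{abstract}
\maketitle

\section{Introduction}

Leray solutions of the 3D stochastic Navier--Stokes equations (SNS) are not known to be unique, so their ergodic theory concerns Markov families of solutions. For non-degenerate noise, a strong Feller family was constructed in \cite{DPD,DO}, exponential mixing was proved in \cite{Od}, and general Markov selections were treated in \cite{FR,R08}. On the torus, Romito and Xu \cite{RX} and Albeverio, Debussche and Xu \cite{ADX} allowed finitely many Fourier modes to be unforced. Both papers leave open the case of a finite-dimensional noise.

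For the 2D SNS, that case goes back to Hairer and Mattingly \cite{HM06}. More recently, Liu, Xiang and Zhang \cite{LXZ} treated a localized coloured noise with slip boundary conditions, and Zhao \cite{Zh} treated white noise along 33 localized directions with no-slip conditions. These 2D results bring two solutions asymptotically close, which gives convergence in Wasserstein-type metrics. In 3D, nothing is known to keep close solutions together after a possible singularity, so one has to make them coincide beforehand. With one Brownian motion, the resulting strong Feller property was obtained in \cite{LX1} for the linear heat equation on an interval.

This paper proves the strong Feller property and the exponential mixing of \cite{ADX} for a noise $q\,dW_t$ of \emph{rank one}. The domain is the torus or any smooth bounded domain with no-slip boundary. The field $q$ is smooth and can be supported in an arbitrarily small ball, and the conclusions hold for every viscosity and every Markov solution. The fields $q$ are constructed, and they form a dense set. We do not claim that they are generic. Unlike \cite{ADX}, we do not prove that the invariant measure has full support.

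The proof rests on an observability estimate for the adjoint of the linearized equation. The field $q$ is a sum of blocks of very weak wave packets. In the iterated brackets $\tilde B(q,\cdot)^nq$ the large scales of $q$ differentiate the packets, which makes up for their small amplitude. Each packet responds to $W$ with its own viscous relaxation time, and it measures one average of the strain of the adjoint state. One can tell $J$ relaxation times apart at the price $e^{C\sqrt J}$, and two blocks used in succession measure about $J^2$ averages. A Carleman inequality carries this information from the ball to the whole domain. The total price is low enough to repeat the estimate infinitely often within a short time, and this produces an exact coupling.

Several ingredients are borrowed. The passage from short times to Markov solutions is that of \cite{FR}. The use of control and weak observability for mixing comes from \cite{HM06,Sh,KNS,LX2}, and the iteration on shrinking intervals from \cite{LR}. We use Norris' lemma \cite{No} in the pathwise form of \cite{HP}. Prescribing a stress by waves is familiar from convex integration \cite{DS}, and our spacing of the frequencies is Newman's \cite{Ne}. For unique continuation, Carleman weights and truncated observations, see \cite{FL}, \cite{FI} and \cite{BRS} respectively.

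Section \ref{s:pre} constructs the noise and states Theorems \ref{t:1} and \ref{t:2}. Section \ref{s:obs} derives the observability estimate from two lemmas, the first of which is proved in Section \ref{s:br}. Section \ref{s:main} proves the main theorems. The appendix contains the Carleman argument and the remaining technical proofs.

\section{Preliminary and main results}\label{s:pre}

\subsection{Notations and the noise}\label{ss:noise}
Let $\OO$ be either $\T^3=(\R/2\pi\Z)^3$ or a bounded connected open subset of $\R^3$ with $C^\infty$ boundary. Let $\OO_d$ be the set of points at distance more than $d$ from the boundary, so that $\OO_d=\OO$ on the torus. Let $\mathcal V$ be the space of smooth, compactly supported, divergence-free fields, with mean zero on the torus. Its closures in $L^2$ and $H^1$ are $H$ and $V$, with norms $|u|$ and $\|u\|=|\nabla u|$. With $\proj$ the orthogonal projection onto $H$, put
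\[
A=-\proj\Delta,\quad D(A)=H^2\cap V,\quad B(u,u')=\proj(u\cdot\nabla u'),\quad \tilde B(u,u')=B(u,u')+B(u',u).
\]
We consider
\begin{equation}\label{e:NS}
dX+[\nu AX+B(X,X)]\,dt=q\,dW_t,\qquad X(0)=x,
\end{equation}
where $\nu>0$ and $W$ is a real standard Brownian motion. We write $\|\mu\|_{var}=\sup_{|\varphi|\le1}\int\varphi\,d\mu$.

Fix a nonempty open set $\omega\subset\OO$, a field $q_0\in\mathcal V$, an integer $k_0$ and $\e_0>0$. We now construct $q$ close to $q_0$.

\emph{Geometry.} After adding to $q_0$ an arbitrarily small element of $\mathcal V$ supported in $\omega$, we may assume that $q_0(\xi_0)\ne0$ for some $\xi_0\in\omega$. Choose unit vectors $p_1,\dots,p_6$, none parallel to $q_0(\xi_0)$, such that the $p_i\otimes p_i$ form a basis of the symmetric matrices. There are unit vectors $\theta_i\perp p_i$, a number $c_0>0$, and a ball $\mathsf B\Subset\omega$ centred at $\xi_0$ of radius less than $1$, such that $q_0\cdot\theta_i\ge2c_0$ on $\mathsf B$. Fix $\chi,\chi_1\in C_c^\infty(\mathsf B;[0,1])$ with $\chi=1$ on a smaller ball $\mathsf B_0$ and $\chi_1=1$ near $\supp\chi$.

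\emph{Scales.} Starting from a large integer $N_1$, put
\[
N_{m+1}=\lceil N_m^{1.01}\rceil,\qquad \Theta_m=\exp(N_m^{3/2}),\qquad \lambda_m=\exp(N_m^{1.51}).
\]
For every fixed $C$ and all large $m$,
\begin{equation}\label{e:scales}
\Theta_m^C\le\lambda_m,\qquad \lambda_m^C\le\Theta_{m+1}.
\end{equation}

\emph{Test functions.} Let $m$ be odd and $N=N_m$. Let $\mathcal T_m$ consist of the functions $\cos(j\cdot\xi)$ and $\sin(j\cdot\xi)$ with $j\in\Z^3$, $|j|_\infty\le N$. For $\mathsf t\in\mathcal T_m$ and $(p,\theta)=(p_i,\theta_i)$, set
\[
F(\xi)=\frac{\chi_1(\xi)}2\int_0^{p\cdot(\xi-\xi_0)}r^2\,\mathsf t(N(\xi-rp))\,dr,\qquad
S_{\mathsf t,i}=\partial_p^2F\,(\theta\otimes p+p\otimes\theta)-2\,\partial_\theta\partial_pF\;p\otimes p.
\]
Then
\begin{equation}\label{e:S}
\dv S_{\mathsf t,i}=\partial_p^3F\,\theta-\partial_\theta\partial_p^2F\,p\in\mathcal V,\qquad
\theta_i\cdot\dv S_{\mathsf t,i}=\mathsf t(N\xi)\ \text{ near }\supp\chi.
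\end{equation}
Let $\mathcal F_m$ be the list of positive and negative parts of the functions $\chi\mathsf t$. Let $\mathcal F_{m+1}$ be the list of positive and negative parts of all the functions $N^{-7}\partial_p^2F$ and $N^{-7}\partial_\theta\partial_pF$. For every $m$, odd or even, $\mathcal F_m$ has at most $CN_m^3$ elements. They take values in $[0,1]$, are supported in $\supp\chi_1$, and have Lipschitz constant at most $CN_m$.

\emph{Wave packets.} Put $s_*=\max(6,k_0+1)$. Call a sequence of integers $s_m\ge s_*$ \emph{admissible} if $s_{m+1}=s_m$ for odd $m$. Given such a sequence, we define $q^0=q_0$ and $q^m=q^{m-1}+g^m$ by induction. At step $m$ we drop the index from $N,\Theta,\lambda,s$ and write
\[
h=q^{m-1},\qquad n=2s+4,\qquad n'=n\ \ (m\text{ even}),\qquad n'=n-1\ \ (m\text{ odd}).
\]
Enumerate the triples $(f,p_i,\theta_i)$, with $f\in\mathcal F_m$ and $i\le6$, as $(f_k,p^k,\theta^k)$, $1\le k\le J$. Let
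\[
\kappa_k=\lambda\exp(kN^{-3/2}),\qquad
\Psi_k[a]=(i\kappa_k)^{-1}\curl\big(a\,e^{i\kappa_k\theta^k\cdot\xi}\,p^k\times\theta^k\big),\quad a\in C_c^\infty(\mathsf B).
\]
Thus $\lambda\le\kappa_k\le\Theta^C\lambda$, and the leading term of $\Psi_k[a]$ is $a\,e^{i\kappa_k\theta^k\cdot\xi}p^k$. With $\varrho_{1/\Theta}$ a standard mollifier of radius $1/\Theta$, put
\begin{equation}\label{e:block}
a_k=\varrho_{1/\Theta}*\Big[f_k^{1/2}\Big(\frac{c_0}{h\cdot\theta^k}\Big)^{n'/2}\Big],\qquad
g_k=\lambda^{-s}\operatorname{Re}\Psi_k[a_k],\qquad g^m=\sum_{k=1}^Jg_k.
\end{equation}
As long as $h\cdot\theta_i\ge c_0$ on $\mathsf B$, the bracket is bounded by $1$. Hence
\begin{equation}\label{e:size}
\|a_k\|_{C^l}\le C_l\Theta^l,\qquad \|g^m\|_{C^l}\le C_l\Theta^{C_l}\lambda^{l-s},\qquad \|h\|_{C^l}\le C_l\Theta^{C_l},
\end{equation}
with constants independent of $m$ and of the admissible sequence.

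We fix $N_1$ so large that, for every admissible sequence, $\sum_m\|g^m\|_{C^{s_*-1}}<\min(c_0,\e_0/2)$. Then the induction never stops. Enlarging $N_1$ if necessary, the limit $q=\lim q^m$ satisfies
\begin{equation}\label{e:tail}
\|q\|_{C^5}+\|q^m\|_{C^5}\le C,\qquad \|q-q^m\|_{C^2}\le\lambda_{m+1}^{-1}.
\end{equation}
If $s_m\to\infty$, then $q\in\mathcal V$ by \eqref{e:scales} and \eqref{e:size}. The sequence will be chosen at the start of Section \ref{s:main}. Finally, the bracket in \eqref{e:block} has $C^{1/2}$ norm at most $C_nN$, so
\begin{equation}\label{e:amp}
\big|a_k^2(h\cdot\theta^k)^{n'}-c_0^{n'}f_k\big|\le C_nN\Theta^{-1/2}.
\end{equation}

\subsection{Main results}
Let $X$ be the canonical process on $C([0,\infty);D(A)')$ and $(\mathcal B_t)$ its filtration.

\begin{defn}
A probability $\PP_x$ is a \emph{Leray solution} from $x\in H$ if, almost surely, $X\in L^\infty_{loc}H\cap L^2_{loc}V$, equation \eqref{e:NS} holds weakly with a $(\mathcal B_t)$-Brownian motion $W$, and $v=X-qW$ satisfies
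\begin{equation}\label{e:energy}
|v(t)|^2+2\int_0^t\big[\nu\Ll\nabla X,\nabla v\Rr+W\Ll B(X,q),v\Rr\big]dr\le|x|^2,\qquad t\ge0.
\end{equation}
For a measurable family $(\PP_x)_{x\in H}$ of Leray solutions, let $P_t(x,\cdot)$ be the law of $X(t)$ under $\PP_x$. The family is a \emph{Markov solution} if, for every $x$ and almost every $r>0$,
\begin{equation}\label{e:markov}
\E_x[\varphi(X(r+t))\mid\mathcal B_r]=P_t\varphi(X(r))\quad\text{for all $t\ge0$ and bounded Borel $\varphi$}.
\end{equation}
\end{defn}

\begin{thm}\label{t:1}
For all $\omega,q_0,k_0,\e_0$ as above there is $q\in\mathcal V$ with
\[
\supp(q-q_0)\subset\omega,\qquad\|q-q_0\|_{C^{k_0}}<\e_0,
\]
such that the following holds for every $\nu>0$. Equation \eqref{e:NS} has a Markov solution. Every Markov solution satisfies \eqref{e:markov} for all $r\ge0$. Moreover, for $x\in H$ and $t>0$ we have $P_t(x,D(A))=1$, and $P_t(x,\cdot)$ is continuous in $t$ for the total variation norm.
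\end{thm}

\begin{thm}\label{t:2}
For the same $q$, every $\nu>0$ and every Markov solution, the map $x\mapsto P_t(x,\cdot)$ is continuous on $V$ in total variation for each $t>0$. In particular $(P_t)$ is strong Feller on $V$ and on $D(A)$. It has a unique invariant probability $\mu_*$. This measure is concentrated on $D(A)$, and every probability $\mu$ on $H$ satisfies
\begin{equation}\label{e:mix}
\|P_t^*\mu-\mu_*\|_{var}\le Ce^{-ct}\Big(1+\int_H|x|^2\mu(dx)\Big),\qquad t\ge0.
\end{equation}
The constants $C,c>0$ depend only on $\OO$, $q$ and $\nu$.
\end{thm}

\begin{rem}
The choice $q_0=0$ gives a noise supported in $\omega$. The rank is minimal, and Theorem \ref{t:2} cannot hold for every nonzero $q$. Indeed, on $\T^3$ take $q=(\sin\xi_3,0,0)$ and $x=a(\sin2\xi_3,0,0)$. The coefficient of $\sin2\xi_3$ in $X(t)$ is then $ae^{-4\nu t}$, so different values of $a$ give singular laws. We do not know whether $\mu_*$ depends on the Markov solution.
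\end{rem}

\subsection{Strong solutions and the adjoint equation}\label{ss:strong}
From now on $\|x\|\le R$ and $\nu\in[1/R,R]$. Constants may depend on $R$ and on the data fixed in Section \ref{ss:noise}, but not on the admissible sequence.

We recall some standard facts (see \cite{Te}). Replace $qW$ by a path $w\in C([0,T];D(A))$ with $w(0)=0$. Then $v=X-w$ solves $v'+\nu Av=-\nu Aw-B(X,X)$. We have
\begin{equation}\label{e:B}
|B(u,u')|\le C\|u\|\,\|u'\|^{1/2}|Au'|^{1/2},\qquad |A^{-1/4}B(u,u')|\le C\|u\|\,\|u'\|.
\end{equation}
For $(x,w)$ in a bounded set and $T$ small, the contraction principle gives a unique solution $v\in C([0,T];V)\cap L^2(0,T;D(A))$, and $\|v(t)\|^2\le\|x\|^2+Ct$. The map $(x,w)\mapsto X\in C([0,T];V)$ is bounded together with its first two derivatives, uniformly in small $T$. We denote the maximal strong solution of \eqref{e:NS} by $U(t,x,W)$. By \eqref{e:energy} and the weak--strong uniqueness argument of \cite{Se}, applied pathwise to $v$, every Leray solution from $x\in V$ equals $U$ as long as $U$ exists.

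The derivative of $X$ in the direction $(u_0,q\int_0^\cdot\ell)$ is the solution of
\begin{equation}\label{e:lin}
u'+\nu Au+\tilde B(X,u)=q\,\ell(t),\qquad u(0)=u_0.
\end{equation}
For $\phi\in V$, let $E=\frac12(\nabla\phi+\nabla\phi^T)$ be its strain. Integration by parts gives
\begin{equation}\label{e:ibp}
\Ll\phi,\tilde B(u,u')\Rr=-2\int E:u\otimes u',\qquad\|\phi\|^2=2|E|^2.
\end{equation}
The adjoint equation on $[0,\tau]$ is therefore
\begin{equation}\label{e:adj}
-\phi'+\nu A\phi=2\proj(EX),\qquad\phi(\tau)\in H,
\end{equation}
and $\Ll u(\tau),\phi(\tau)\Rr=\Ll u_0,\phi(0)\Rr+\int_0^\tau\ell\,\Ll\phi,q\Rr\,dt$. The energy estimate and the mild formulation give
\begin{equation}\label{e:basic}
\sup_t|\phi(t)|^2+\int_0^\tau\|\phi\|^2dt+\sup_t(\tau-t)\|\phi(t)\|^2\le C|\phi(\tau)|^2.
\end{equation}
The same bounds hold forward in time for \eqref{e:lin} with $\ell=0$. For $|\phi(\tau)|=1$, the energy estimate also shows that $\phi\in L^2(0,\tau;V)$ is a Lipschitz function of $w$.

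Put $\alpha=0.45$ and $I(r)=[r\tau,(1-r)\tau]$. For small $\tau$, Brownian scaling shows that
\begin{equation}\label{e:holder}
|W(t)-W(t')|\le|t-t'|^\alpha\quad\text{on }[0,\tau]
\end{equation}
holds with probability at least $1-\tau^2$. The next two lemmas are proved in Appendix \ref{ss:tech}.

\begin{lem}\label{l:global}
Let $\tau$ be small, let \eqref{e:holder} hold, let $w=qW$ or $w=q^mW$, and let $|\phi(\tau)|=1$. For fixed $r\in(0,1/2)$, both $v$ and $\phi$ are bounded by $C\tau^{-C}$ in $C^\alpha(I(r);D(A))\cap C^{1+\alpha}(I(r);H)$. Moreover $\|X\|_{L^\infty(I(r)\times\OO)}\le C\tau^{-3/8}$.
\end{lem}

\begin{lem}\label{l:local}
Let $\dv u=0$ and $\pm\partial_tu-\nu\Delta u+\nabla\pi=f$ in a space-time cylinder $\mathcal Q$ of bounded size. Let $\mathcal Q'\subset\mathcal Q$ be a cylinder at distance $\delta\le1$ from $\partial\mathcal Q$. For every integer $l\ge-1$,
\[
\|u\|_{L^\infty H^{l+1}(\mathcal Q')}+\|u\|_{L^2H^{l+2}(\mathcal Q')}\le C_l\delta^{-C_l}\big(\|f\|_{L^2H^l(\mathcal Q)}+\|u\|_{L^\infty L^2(\mathcal Q)}\big).
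\]
\end{lem}

\section{Observability estimate for the adjoint equation}\label{s:obs}

For odd $m$, put
\[
\tau_m=\tau_{m+1}=N_m^{-1},\qquad \e_m=\exp(-N_m^{0.59}),\qquad \Gamma_m=\Theta_{m+2}.
\]

\begin{thm}\label{t:obs}
For all $s\ge s_*$ and $R\ge1$ there is $m_0(s,R)$ with the following property. Take any admissible sequence and any odd $m\ge m_0$ with $s_m=s$. Let $\nu\in[1/R,R]$, $\|x\|\le R$ and $\tau=\tau_m$. With probability at least $1-\tau$, \eqref{e:holder} holds and all solutions of \eqref{e:adj} satisfy
\begin{equation}\label{e:obs}
|\phi(0)|^2\le\e_m^4|\phi(\tau)|^2+\Gamma_m^2\int_0^\tau\Ll\phi(t),q\Rr^2dt.
\end{equation}
\end{thm}

We use two lemmas, proved in Section \ref{s:br} and Appendix \ref{ss:carl}. In both of them $s_m=s$, the index $m$ is large in terms of $s$ and $R$, $\tau=\tau_m$, condition \eqref{e:holder} holds, and $\phi$ is any solution of \eqref{e:adj} with $|\phi(\tau)|=1$.

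\begin{lem}\label{l:block}
If $m$ is even, let $K=q$ and $h_0=h$. If $m$ is odd, let $K=h_0=\dv S_{\mathsf t,i}$ for any $\mathsf t\in\mathcal T_m$ and $i\le6$. In the notation of step $m$ of the construction, put
\[
b_k(t)=\int a_k^2\,(h\cdot\theta^k)^{n-1}(h_0\cdot\theta^k)\;E(t):p^k\otimes p^k\,d\xi.
\]
There are $\beta=\beta(s)$ and an event $\Omega_m$ of probability at least $1-\lambda_m^{-1/8}$, not depending on $\phi$ or $K$, on which, for $r\in\{\frac1{20},\frac1{10}\}$,
\[
\|\Ll\phi,K\Rr\|_{L^2(I(r))}\le\lambda_m^{-\beta}\quad\Longrightarrow\quad\max_k\|b_k\|_{L^2(I(2r))}\le\lambda_m^{-1/7}.
\]
\end{lem}

\begin{lem}\label{l:prop}
Let $m$ be odd and suppose that
\begin{equation}\label{e:fourier}
\Big\|\int\chi E\,e^{-ij\cdot\xi}d\xi\Big\|_{L^2(I(1/5))}\le\Theta_m^{-1/4}\qquad\text{for all }j\in\Z^3,\ |j|_\infty\le N_m^2.
\end{equation}
Then $|\phi(0)|\le\e_m^2$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t:obs}]
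We work on the intersection of $\Omega_m$, $\Omega_{m+1}$ and \eqref{e:holder}, and normalize $|\phi(\tau)|=1$. If $\|\Ll\phi,q\Rr\|_{L^2(0,\tau)}>\lambda_{m+1}^{-\beta}$, then \eqref{e:obs} follows from \eqref{e:basic} and \eqref{e:scales}.

Otherwise, apply Lemma \ref{l:block} to the even block $m+1$. The $p_i\otimes p_i$ form a basis, so \eqref{e:amp} and \eqref{e:basic} give
\[
\Big\|\int fE\,d\xi\Big\|_{L^2(I(1/10))}\le\Theta_{m+1}^{-1/3},\qquad f\in\mathcal F_{m+1}.
\]
By the definition of $\mathcal F_{m+1}$, each function $\Ll\phi,\dv S_{\mathsf t,i}\Rr=-\int E:S_{\mathsf t,i}$ then has norm at most $CN_m^7\Theta_{m+1}^{-1/3}\le\lambda_m^{-\beta}$ in $L^2(I(1/10))$.

We can now apply Lemma \ref{l:block} to the odd block $m$, for each $(\mathsf t,i)$. By \eqref{e:S} and \eqref{e:amp},
\[
\Big\|\int\chi(\xi)\,\mathsf t'(\xi)\,\mathsf t(N_m\xi)\,E:p_i\otimes p_i\,d\xi\Big\|_{L^2(I(1/5))}\le\Theta_m^{-1/3},\qquad\mathsf t,\mathsf t'\in\mathcal T_m,\ i\le6.
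\]
Every $j$ with $|j|_\infty\le N_m^2$ has the form $j'+N_mj''$ with $|j'|_\infty,|j''|_\infty\le N_m$. Hence \eqref{e:fourier} holds, and Lemma \ref{l:prop} gives \eqref{e:obs}.
\end{proof}

\section{H\"ormander brackets and wave packets}\label{s:br}

In this section $m$ is fixed and we write $g=g^m$. The notation $a\lesssim b$, or $a=O(b)$, means $|a|\le C\Theta^Cb$ with $C$ independent of $m$. The constant may depend on $s$, on $R$ and on the norm being estimated. By \eqref{e:scales}, such a factor is smaller than any fixed positive power of $\lambda$ once $m$ is large. A function is \emph{slow} if each of its $C^l$ norms is $\lesssim1$. The functions $h,h_0,a_k$ are slow, and $J$, $\tau^{-1}$, $\kappa_k/\lambda$ are all $\lesssim1$.

\subsection{Some Gaussian processes}
Extend $W$ to a two-sided Brownian motion. Let $\mu_k=\nu\kappa_k^2$ and
\[
z_k(t)=\int_{-\infty}^te^{-\mu_k(t-t')}dW_{t'},\qquad\zeta_k(t)=\frac1{2\mu_k}\int_\R e^{-\mu_k|t-t'|}dW_{t'}.
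\]
Then $dz_k=-\mu_kz_k\,dt+dW$ and $-\zeta_k'+\mu_k\zeta_k=z_k$. Define
\[
\mathsf Df(t)=f(t+2\lambda^{-2})-2f(t+\lambda^{-2})+f(t),\qquad\Xi_k=\lambda^3\,\mathsf D\zeta_k.
\]
Divide $[0,1]$ into $\lfloor\lambda\rfloor$ equal intervals, called windows. The next lemma is proved in Appendix \ref{ss:gauss}.

\begin{lem}\label{l:gauss}
For large $m$, the following hold on an event $\Omega_m$ of probability at least $1-\lambda^{-1/8}$.
\begin{enumerate}
\item On every interval in $[0,1]$ of length $\delta\le\lambda^{-1}$, the oscillation of $W$ is at least $\delta^{0.53}$.
\item For all $k$, $|z_k|\le\Theta\lambda^{-1}$ and $|\zeta_k|\le\Theta\lambda^{-3}$ on $[0,2]$.
\item Every $c:[0,1]\to\R^J$ that is constant on each window satisfies
\[
\int_0^1|c|^2dt\lesssim\int_0^1\Big|\sum_kc_k\Xi_k\Big|^2dt+\lambda^{-1/3}\sup|c|^2.
\]
\end{enumerate}
\end{lem}

\subsection{Proof of Lemma \ref{l:block}}
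Replace $q$ by $q^m=h+g$, both in the equation and in $K$. By \eqref{e:tail} and the Lipschitz dependence of $\phi$ on $w$, this changes $\Ll\phi,K\Rr$ and $b_k$ by $O(\lambda_{m+1}^{-1})$ in $L^2(0,\tau)$. This is smaller than any fixed power of $\lambda^{-1}$, so we may assume that the noise is $(h+g)\,dW$.

Write $L_u=\tilde B(u,\cdot)$ and define
\[
K_0=h_0+\iota g,\qquad K_{j+1}=(L_h+L_g)K_j,\qquad Y_j=\Ll\phi,K_j\Rr,
\]
where $\iota=1$ for even $m$ and $\iota=0$ for odd $m$. The hypothesis becomes $\|Y_0\|_{L^2(I(r))}\le2\lambda^{-\beta}$. Let $K_j^{(i)}$ be the part of $K_j$ that is homogeneous of degree $i$ in $g$. Since $\proj$ is bounded on each $H^l(\OO)$, the Leibniz rule gives
\begin{equation}\label{e:Kj}
\|K_j^{(i)}\|_{H^l}\lesssim\lambda^{j+l-is},\qquad K_j^{(0)}\text{ is slow}\qquad(j\le n,\ l\ge0).
\end{equation}
All the arguments below are pathwise, so $\phi$ need not be adapted.

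\emph{Step 1. The bracket $Y_n$ is bounded.} By \eqref{e:ibp} and \eqref{e:adj},
\[
Y_j'=WY_{j+1}+R_j,\qquad R_j=\nu\Ll A^{4/5}\phi,A^{1/5}K_j\Rr-2\int E:v\otimes K_j.
\]
The field $K_j$ need not vanish on the boundary, but $H\cap H^1$ embeds in $D(A^{1/5})$ by \cite{FM}. Interpolating the bounds of Lemma \ref{l:global} shows that $\phi$ is H\"older continuous in $D(A^{4/5})$ with exponent $\frac15+\frac45\alpha=0.56$. Hence, on $I(r)$,
\[
\|Y_j\|_{C^{1+\alpha}}+\|R_j\|_{C^{0.56}}\le M:=\lambda^{n+3},\qquad j\le n.
\]

Suppose that $j<n$ and $\sup_{I(r)}|Y_j|\le\delta^4$ with $\delta\le M^{-200}$. A difference quotient with step $\delta^2$ gives $\sup|Y_j'|\le2\delta^2+M\delta^{0.9}$. Given $t\in I(r)$, Lemma \ref{l:gauss}(1) provides $t_1,t_2\in I(r)$ within distance $\delta$ of $t$ such that $|W(t_1)-W(t_2)|\ge\delta^{0.53}$. Subtracting the equations for $Y_j'$ at $t_1$ and $t_2$, we get
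\[
\delta^{0.53}|Y_{j+1}(t)|\le CM\delta^{0.56}.
\]
Thus $\sup|Y_{j+1}|\le\delta^{0.02}=(\delta^4)^{1/200}$. The Lipschitz bound on $Y_0$ gives $\sup|Y_0|\le CM\lambda^{-2\beta/3}$. If $\beta=\beta(s)$ is large enough, we can therefore iterate $n$ times and obtain
\begin{equation}\label{e:Yn}
\sup_{I(r)}|Y_n|\le1.
\end{equation}

\emph{Step 2. Interior regularity.} In this step ``bounded'' means $\lesssim1$ on $I(r')\times\OO'$, for every fixed $r'>0$ and $\OO'\Subset\OO$. Put $z=\sum z_kg_k$, $\bar X=X-z$ and $u=\bar X-Wh$. By Lemma \ref{l:gauss}(2), $z$ is bounded in $L^\infty H^{s+1}$. We have
\[
\partial_tu-\nu\Delta u+\nabla\pi=-\dv(X\otimes X)+\nu W\Delta h+\nu\sum_kz_k(\Delta+\kappa_k^2)g_k.
\]
The last two terms are bounded in $L^\infty H^s$, because $\|(\Delta+\kappa_k^2)g_k\|_{H^s}\lesssim\lambda$. Also $\|X\otimes X\|_{H^{l+1}}\le C\|X\|_{L^\infty}\|X\|_{H^{l+1}}$. Starting from Lemma \ref{l:global}, we apply Lemma \ref{l:local} to $u$ with $l=1,\dots,s$, and then to $\phi$ with $l=1,\dots,s+1$. This gives the bounds
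\begin{equation}\label{e:reg}
\bar X\in L^\infty H^{s+1}\cap L^2H^{s+2},\qquad\phi\in L^\infty H^{s+2}\cap L^2H^{s+3},\qquad E\bar X\in L^2H^{s+2}.
\end{equation}

By the curl of \eqref{e:adj}, $\curl\phi'$ is bounded in $L^\infty H^1$. Since $\phi'$ is divergence-free and bounded in $L^\infty L^2$, it is bounded in $L^\infty H^2$. Interpolation with the $C^\alpha L^2$ bound of Lemma \ref{l:global} shows that
\begin{equation}\label{e:time}
E\ \text{ is bounded in }\ C^{1+\alpha/2}L^2.
\end{equation}

\emph{Step 3. The structure of $K_n$.} Let $\mathcal K=\supp q_0\cup\overline{\mathsf B}$, a fixed compact subset of $\OO$. For $l\ge0$, let $\|\cdot\|_l$ be the norm of $H^l(\OO)$ and $\|\cdot\|_{-l}$ the dual norm. Write $f\in\WW(a)$ if $\|f\|_l\lesssim\lambda^{a+l}$ for every $l\in\Z$. We use four facts.
\begin{itemize}
\item A slow function compactly supported in $\mathsf B$, multiplied by $e^{i\kappa_k\theta^k\cdot\xi}$, lies in $\WW(0)$. This follows by integration by parts.
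\item Multiplication by a slow function preserves $\WW(a)$.
\item The self-adjoint operator $\proj$ preserves $\WW(a)$.
\item The operator $h\cdot\nabla$ maps $\WW(a)$ into $\WW(a+1)$. No boundary term arises in the negative norms, since $h$ has compact support.
\end{itemize}
For slow $u\in\mathcal V$ and slow $a$, direct differentiation gives
\[
L_u\Psi_k[a]=i\kappa_k\Psi_k[(u\cdot\theta^k)a]+\proj f,\qquad f\in\WW(0),\quad\supp f\subset\mathcal K.
\]
By the symmetry of $\tilde B$, and since $h_0=h$ when $\iota=1$,
\[
K_n^{(1)}=(1+\iota)L_h^{n-1}L_{h_0}g+\sum_{j=1}^{n-1}L_h^{n-1-j}L_gK_j^{(0)}.
\]
Here $L_gK_j^{(0)}$ is the projection of an element of $\WW(1-s)$ supported in $\mathcal K$. In the sum it is followed by at most $n-2$ operators $L_h$. As $n-s=s+4$ and $n$ is even, we obtain
\begin{equation}\label{e:K1}
K_n^{(1)}=\lambda^{s+4}\sum_k\gamma_kG_k+\proj f,\qquad f\in\WW(s+3),\quad\supp f\subset\mathcal K,
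\end{equation}
where
\[
G_k=\operatorname{Re}\Psi_k\big[a_k(h\cdot\theta^k)^{n-1}(h_0\cdot\theta^k)\big],\qquad\gamma_k=(1+\iota)(-1)^{n/2}(\kappa_k/\lambda)^n.
\]
Note that $1\le|\gamma_k|\lesssim1$. By \eqref{e:reg}, $\Ll\phi,f\Rr=O(1)$ in $L^2(I(r))$.

The remaining part of $Y_n$ is
\[
\bar Y=\Ll\phi,K_n-K_n^{(1)}\Rr=-2\int E:\big[h\otimes(K_{n-1}-K_{n-1}^{(1)})+g\otimes(K_{n-1}-K_{n-1}^{(0)})\big].
\]
The bracket does not depend on time and is supported in $\mathcal K$. By \eqref{e:Kj}, its $L^2$ norm is $\lesssim\lambda^{n-1-2s}=\lambda^3$. Hence \eqref{e:time} gives
\begin{equation}\label{e:slow}
|\mathsf D\bar Y|\lesssim\lambda^3(\lambda^{-2})^{1+\alpha/2}=\lambda^{1-\alpha}\quad\text{on }I(r).
\end{equation}

\emph{Step 4. The response of one packet.} Since $G_k\in\mathcal V$, the function $F_k=\Ll\phi,G_k\Rr$ satisfies
\[
-F_k'+\mu_kF_k=\nu\Ll\phi,(\Delta+\kappa_k^2)G_k\Rr+2\Ll E\bar X,G_k\Rr+2\sum_jz_j\int E:g_j\otimes G_k.
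\]
We have $(\Delta+\kappa_k^2)G_k\in\WW(1)$ and $G_k\in\WW(0)$. By \eqref{e:reg}, the first two terms are $O(\lambda^{-s-2})$ in $L^2(I(r/2))$.

In $g_j\otimes G_k$ the wave vectors are $\pm\kappa_j\theta^j\pm\kappa_k\theta^k$. Apart from the zero vector, which occurs for $j=k$, they all have length at least $\lambda N^{-3/2}$. One integration by parts therefore gives
\[
2\int E:g_j\otimes G_k=\lambda^{-s}\big(\delta_{jk}b_k+O(\lambda^{-1})\big).
\]
Also $|b_k|+|b_k'|\lesssim1$ by \eqref{e:time}. Using Lemma \ref{l:gauss}(2), we find
\[
\Big(-\frac d{dt}+\mu_k\Big)\big(F_k-\lambda^{-s}\zeta_kb_k\big)=O(\lambda^{-s-2})\quad\text{in }L^2(I(r/2)).
\]
Integrate backwards from the right end of $I(r/2)$. On $I(r)$ the terminal value is damped by $e^{-\mu_kr\tau/2}$, which is negligible. Young's inequality yields
\begin{equation}\label{e:resp}
F_k=\lambda^{-s}\zeta_kb_k+O(\lambda^{-s-4})\quad\text{in }L^2(I(r)).
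\end{equation}

\emph{Step 5. Separating the packets.} By \eqref{e:Yn}, \eqref{e:K1} and \eqref{e:resp},
\[
\lambda^4\sum_k\gamma_k\zeta_kb_k+\bar Y=O(1)\quad\text{in }L^2(I(r)).
\]
Apply $\mathsf D$ and divide by $\lambda$. Since $\mathsf D(\zeta_kb_k)=b_k\mathsf D\zeta_k+O(\lambda^{-5})$, estimate \eqref{e:slow} gives
\[
\Big\|\sum_k\gamma_kb_k\Xi_k\Big\|_{L^2(I(3r/2))}\lesssim\lambda^{-\alpha}.
\]
On each window contained in $I(3r/2)$, let $c_k$ be the value of $\gamma_kb_k$ at its left end. On the other windows let $c_k=0$. The former windows cover $I(2r)$, and on them $c_k-\gamma_kb_k=O(\lambda^{-1})$ and $\Xi_k=O(1)$. Lemma \ref{l:gauss}(3) now gives $\|b_k\|^2_{L^2(I(2r))}\lesssim\lambda^{-1/3}$. For large $m$ this proves the lemma. \qed

\section{Proof of the main theorems}\label{s:main}

Choose an admissible sequence with $s_m\to\infty$ so slowly that $m\ge m_0(s_m,s_m)$ for all large odd $m$. This is possible because $m_0$ does not depend on the sequence. The resulting $q$ belongs to $\mathcal V$ and does not depend on $\nu$. For any fixed $\nu$ and $R$, the conclusion of Theorem \ref{t:obs} holds for all large odd $m$.

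\subsection{Continuity in total variation}
Let $\bar P_t\varphi(x)$ be the expectation of $\varphi(U(t,x,W))$ on the event that $U$ still exists at time $t$. This defines a sub-Markov semigroup on $V$.

\begin{lem}\label{l:step}
Fix $R$ and let $m$ be odd and large. Let $\tau=\tau_m$, $\|x\|\le R$ and $\|x-y\|\le\Gamma_m^{-4}$. There are processes $W,\tilde W$ on $[0,2\tau]$ such that $W$ is a Brownian motion, the law of $\tilde W$ is within $\tau$ of Wiener measure in total variation, and, with probability at least $1-2\tau$, both solutions below exist and
\[
\|U(2\tau,x,W)-U(2\tau,y,\tilde W)\|\le\e_m\|x-y\|.
\]
\end{lem}

\begin{proof}
Write $\e=\e_m$, $\Gamma=\Gamma_m$, $\delta=\Gamma^{-2}$ and $u_0=y-x$. Let $W',W''$ be independent Brownian motions and put $W=\sqrt{1-\delta^2}\,W'+\delta W''$.

Linearize along $U(\cdot,x,W')$, and write the solution of \eqref{e:lin} as $u(\tau)=\mathcal Ju_0+\mathcal A\ell$. On the event that \eqref{e:holder} and \eqref{e:obs} hold for $W'$, put
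\[
\mathcal M=\e^4+\Gamma^2\mathcal A\mathcal A^*,\qquad\phi_1=\mathcal M^{-1}\mathcal Ju_0,\qquad\ell=-\Gamma^2\mathcal A^*\phi_1.
\]
Put $\ell=0$ off this event and on $(\tau,2\tau]$. Then $\ell$ is a Borel function of $W'$.

Inequality \eqref{e:obs} says that $\mathcal J\mathcal J^*\le\mathcal M$. Hence
\[
\Ll\mathcal M\phi_1,\phi_1\Rr=\Ll u_0,\mathcal J^*\phi_1\Rr\le|u_0|\Ll\mathcal M\phi_1,\phi_1\Rr^{1/2}.
\]
Since $u(\tau)=\e^4\phi_1$, we get $|u(\tau)|\le\e^2|u_0|$ and $\|\ell\|_{L^2}\le\Gamma|u_0|$. The forward version of \eqref{e:basic} gives $\|u(2\tau)\|\le C\tau^{-1/2}\e^2|u_0|$ as long as $|W'|\le1$ on $[0,2\tau]$.

Set $\tilde W=W+\int_0^\cdot\ell$. Conditionally on $W'$, this is a deterministic shift of $W''$, of Cameron--Martin norm at most $\delta^{-1}\Gamma|u_0|\le C\Gamma^{-1}$. So the laws of $\tilde W$ and $W$ differ by at most $C\Gamma^{-1}\le\tau$.

With probability at least $1-\tau$, both $|W'|$ and $|W''|$ stay below $1/4$ on $[0,2\tau]$, and then $|W-W'|\le\delta$. The bound on the second derivative of the solution map gives
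\[
\|U(2\tau,y,\tilde W)-U(2\tau,x,W)-u(2\tau)\|\le C(\delta+\Gamma\|u_0\|)\,\Gamma\|u_0\|\le C\Gamma^{-1}\|u_0\|.
\]
Finally $C\tau^{-1/2}\e^2+C\Gamma^{-1}\le\e$ for large $m$.
\end{proof}

\begin{prop}\label{p:tv}
For all $R,t_0,\eta>0$ there is $\rho>0$ such that every Markov solution satisfies
\[
\|P_t(x,\cdot)-P_t(y,\cdot)\|_{var}\le\eta\qquad\text{if }t\ge t_0,\ \|x\|\le R,\ \|x-y\|\le\rho.
\]
\end{prop}

\begin{proof}
Take a large odd $m_1$. For $m=m_1,m_1+2,\dots$ in turn, perform $\lceil N_m^{0.98}\rceil$ steps of length $2\tau_m$. Number all the steps $j=0,1,\dots$, and let $m(j)$ be the index used at step $j$. Put
\[
T_j=\sum_{i\ge j}2\tau_{m(i)},\qquad\rho_0=\Gamma_{m_1}^{-4},\qquad\rho_{j+1}=\e_{m(j)}\rho_j.
\]
Then $T_0\le C\sum_{m\ge m_1}N_m^{-0.02}$, which tends to $0$ as $m_1\to\infty$. The steps with index $m$ multiply $\rho_j$ by at most $\exp(-N_m^{1.57})$. This is less than $\Gamma_{m+2}^{-4}$, because $\frac32(1.01)^4<1.57$. Thus $\rho_j\le\Gamma_{m(j)}^{-4}$ for every $j$.

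Let $\varphi$ be Lipschitz on $V$ with $|\varphi|\le1$. Let $\pi_j(x)$ be the probability that $\|U(t,x,W)\|$ exceeds $R+1$ at some time $t\le T_j$. Define
\[
e_j=\sup_{\|x-y\|\le\rho_j}\big(|\bar P_{T_j}\varphi(x)-\bar P_{T_j}\varphi(y)|-2\pi_j(x)\big)^+.
\]
Only points with $\|x\|\le R+1$ contribute. The semigroup property, Lemma \ref{l:step} with radius $R+1$, and the inequality $\bar P_{2\tau_{m(j)}}\pi_{j+1}\le\pi_j$ give
\[
e_j\le e_{j+1}+5\tau_{m(j)}.
\]
Since $T_j\to0$, $\rho_j\to0$ and $\varphi$ is Lipschitz, the facts in Section \ref{ss:strong} give $e_j\to0$. Hence $e_0\le3T_0$. This bound does not involve the Lipschitz constant of $\varphi$, so
\[
\|\bar P_{T_0}(x,\cdot)-\bar P_{T_0}(y,\cdot)\|_{var}\le3T_0+2\pi_0(x)\qquad\text{if }\|x-y\|\le\rho_0.
\]
The same bound holds at all later times.

Suppose that $2T_0\le t_0$. Choose $r\in[T_0,2T_0]$ at which \eqref{e:markov} holds for both $x$ and $y$. For $t\ge t_0$, the distance between $P_t(x,\cdot)$ and $P_t(y,\cdot)$ is at most their distance at time $r$. By weak--strong uniqueness, the latter is at most $3T_0+2\pi_0(x)$ plus the probabilities that the two strong solutions cease to exist by time $2T_0$. All these terms tend to $0$ as $m_1\to\infty$, uniformly in $\|x\|\le R$.
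\end{proof}

\subsection{Proof of Theorem \ref{t:1}}
The existence of a Markov solution for trace class noise is due to Romito \cite[Theorem 2.3]{R09}. He writes \eqref{e:energy} with the Ornstein--Uhlenbeck process in place of $qW$. The two forms are equivalent, since the difference of these processes is $C^1$ in time with values in $D(A)$ and can be used as a test function.

His theorem is stated on the torus, but the proof does not use periodicity. It applies the selection theorem \cite[Theorem 2.8]{FR}, which holds for any Gelfand triple, to the sets of Leray solutions that satisfy the energy inequality also from almost every starting time. These sets are convex. They are nonempty, compact and measurable in $x$ by Galerkin approximation and the compactness of $V\subset H$. They are stable under conditioning and concatenation at almost every time, because the inequality is pathwise. The proof thus applies to $\OO$ unchanged.

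Now take any Markov solution. Call $r>0$ \emph{regular} for $x$ if \eqref{e:markov} holds at $r$ and $P_r(x,V)=1$. Almost every $r$ is regular. If $x\in V$, then $X(r)\to x$ in $V$ almost surely as $r\to0$. By Proposition \ref{p:tv},
\[
\sup_{t\ge t_0}\|P_{t+r}(x,\cdot)-P_t(x,\cdot)\|_{var}\to0\qquad\text{as $r\to0$ along regular times}.
\]
Given two close times $t,t'\ge t_0$, there is a slightly larger $t''$ for which $t''-t$ and $t''-t'$ are both regular. Hence $t\mapsto P_t(x,\cdot)$ is continuous in total variation on $(0,\infty)$. For $x\in H$, the same follows from $P_t(x,\cdot)=\int P_r(x,dy)P_{t-r}(y,\cdot)$ with $r$ small and regular.

By this continuity, the identities $P_r(x,V)=1$ and $P_{r+t}=P_rP_t$ extend to all $r>0$. Let $r'<r$ be regular and let $F$ be bounded and $\mathcal B_{r'}$-measurable. Then
\[
\E_x[F\varphi(X(r+t))]=\E_x[F\,P_{r-r'}P_t\varphi(X(r'))]=\E_x[F\,P_t\varphi(X(r))].
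\]
The paths are continuous in $D(A)'$, so these $\mathcal B_{r'}$ generate $\mathcal B_r$. This proves \eqref{e:markov} for every $r$.

Finally, Lemma \ref{l:global} shows that $P_r(y,D(A))\to1$ as $r\to0$ for each $y\in V$. Therefore
\[
P_t(x,D(A))=\int P_{t-r}(x,dy)P_r(y,D(A))=\int P_t(x,dy)P_r(y,D(A))+o(1)\to1.
\]
This completes the proof. \qed

\subsection{Proof of Theorem \ref{t:2}}
The continuity in $x$ is Proposition \ref{p:tv}. We next obtain a Lyapunov bound. Apply It\^o's formula to $|X|^2-|v|^2=2W\Ll v,q\Rr+W^2|q|^2$ and add \eqref{e:energy}. After localization this gives
\[
\E_x|X(t)|^2+2\nu\,\E_x\int_0^t\|X\|^2dr\le|x|^2+|q|^2t.
\]
By the Markov property the corresponding inequality holds between any two times. Hence, for some $c,M>0$,
\begin{equation}\label{e:lyap}
\E_x|X(t)|^2\le e^{-ct}|x|^2+M.
\end{equation}

\begin{lem}\label{l:small}
There are $T>0$ and $\vartheta\in(0,1)$, independent of the Markov solution, such that $e^{-cT}\le1/2$ and
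\[
\|P_{T+1}(x,\cdot)-P_{T+1}(y,\cdot)\|_{var}\le2-2\vartheta\qquad\text{if }|x|^2,|y|^2\le8M.
\]
\end{lem}

\begin{proof}
Let $V_\delta$ be the closed ball of radius $\delta$ in $V$. By Proposition \ref{p:tv}, for small $\delta$ we have $\|P_1(x',\cdot)-P_1(y',\cdot)\|_{var}\le1$ for $x',y'\in V_{2\delta}$. Let $\eta\ll\delta$, and let $\pi>0$ be the probability of the event $\sup_{[0,T]}|W|\le\eta$.

On this event, a strong solution with $\|v\|\le2\delta$ satisfies $\frac d{dt}\|v\|^2+\nu|Av|^2\le C\eta^2$, by \eqref{e:B}. So a solution starting in $V_\delta$ stays in $V_{2\delta}$ up to time $T$. Here $\delta$ and $\eta$ do not depend on $T$.

On the same event, \eqref{e:energy} gives $\int_0^T\|X\|^2dt\le C|x|^2+C\eta^2T$. For small $\eta$ and large $T$ this is at most $\delta^2T/2$, so $X$ spends at least half of $[0,T]$ in $V_\delta$. Hence $P_t(x,V_\delta)\ge\pi/2$ for some $t\le T$, and $P_T(x,V_{2\delta})\ge\pi^2/2$. The lemma follows with $\vartheta=\pi^4/8$.
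\end{proof}

We conclude by the argument for Harris' theorem in \cite{HM11}. Put $b=\vartheta/(2M)$, $\Sigma=|x|^2+|y|^2$ and $\mathsf d(x,y)=1_{x\ne y}(2+b\Sigma)$. Take a maximal coupling of $P_{T+1}(x,\cdot)$ and $P_{T+1}(y,\cdot)$. By \eqref{e:lyap} and Lemma \ref{l:small}, the expectation of $\mathsf d$ is at most
\[
2+\tfrac34b\Sigma\quad\text{if }\Sigma\ge8M,\qquad\qquad 2-\vartheta+\tfrac12b\Sigma\quad\text{if }\Sigma<8M.
\]
Thus $P_{T+1}$ contracts the Lipschitz seminorm associated with $\mathsf d$ by a fixed factor less than $1$. It follows that
\[
\|P_t(x,\cdot)-P_t(y,\cdot)\|_{var}\le Ce^{-ct}(1+|x|^2+|y|^2),
\]
with a new $c>0$. Together with \eqref{e:lyap}, this shows that $P_t(0,\cdot)$ is Cauchy in total variation as $t\to\infty$. Its limit $\mu_*$ is invariant and satisfies \eqref{e:mix}. Since $P_t(x,\cdot)\to\mu_*$ for every $x$, there is no other invariant probability. Theorem \ref{t:1} gives $\mu_*(D(A))=1$. \qed

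\section{Appendix}

\subsection{A Carleman inequality and proof of Lemma \ref{l:prop}}\label{ss:carl}
Let $m$ be odd and put
\[
N=N_m,\qquad\tau=N^{-1},\qquad d=N^{-0.8},\qquad\sigma=N^{1.4}.
\]
By \cite[Lemma 1.1]{FI}, there is a smooth $\psi$ that is positive in $\OO$, vanishes on $\partial\OO$, and has no critical point in $\overline\OO\setminus\mathsf B_0$. On the torus, take a positive Morse function and move its critical points into $\mathsf B_0$ by a diffeomorphism. Put
\[
\rho=e^{\Lambda\psi},\qquad\Phi(t,\xi)=\sigma\big(\rho(\xi)-\gamma(t/\tau)\big),\qquad\|f\|_\Phi=\|e^\Phi f\|_{L^2((0,\tau)\times\OO)}.
\]
Here $\gamma\ge0$ is a fixed smooth function, equal to $0$ on $[\frac13,\frac23]$ and to $\max\rho$ outside $[\frac14,\frac34]$. The following inequality is classical. We include its proof because the dependence on $\tau$ matters.

\begin{lem}\label{l:carl}
Fix $\Lambda$ large and let $a\in\{0,1/\nu\}$. For large $N$ and all $f\in C_c^\infty((0,\tau)\times\OO)$,
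\[
\mathcal N(f):=\sigma^3\|f\|_\Phi^2+\sigma\|\nabla f\|_\Phi^2\le C\|(a\partial_t+\Delta)f\|_\Phi^2+C\sigma^3\|1_{\mathsf B_0}f\|_\Phi^2.
\]
\end{lem}

\begin{proof}
With $w=e^\Phi f$ we have $e^\Phi(a\partial_t+\Delta)f=\mathsf Sw+\mathsf Aw$, where
\[
\mathsf S=\Delta+\sigma^2|\nabla\rho|^2-a\Phi_t,\qquad\mathsf A=a\partial_t-2\sigma\nabla\rho\cdot\nabla-\sigma\Delta\rho.
\]
The operator $\mathsf S$ is symmetric and $\mathsf A$ is antisymmetric. Computing their commutator gives
\[
\|\mathsf Sw+\mathsf Aw\|_{L^2}^2\ge\|\mathsf Sw\|_{L^2}^2+\iint\Big[4\sigma\nabla^2\rho(\nabla w,\nabla w)+\big(4\sigma^3\nabla^2\rho(\nabla\rho,\nabla\rho)-\sigma\Delta^2\rho+a^2\Phi_{tt}\big)w^2\Big].
\]
Since $\sigma\tau\to\infty$, we have $\Phi_t=o(\sigma^2)$ and $\Phi_{tt}=o(\sigma^3)$. With $C_0$ independent of $\Lambda$,
\[
\nabla^2\rho\ge-C_0\Lambda\rho,\qquad\nabla^2\rho(\nabla\rho,\nabla\rho)\ge\rho^3(\Lambda^4|\nabla\psi|^4-C_0\Lambda^3).
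\]
Testing $\mathsf Sw$ against $\sigma\Lambda\rho w$ gives
\[
\iint\sigma\Lambda\rho|\nabla w|^2\le\frac{\|\mathsf Sw\|_{L^2}^2}{4C_0+1}+\sigma^3\iint\big(C_0\Lambda^3\rho^3+o(1)\big)w^2.
\]
Consequently, with $C_0'$ independent of $\Lambda$,
\[
\|\mathsf Sw+\mathsf Aw\|_{L^2}^2\ge\iint\Big[\sigma\Lambda\rho|\nabla w|^2+\sigma^3\rho^3\big(4\Lambda^4|\nabla\psi|^4-C_0'\Lambda^3-o(1)\big)w^2\Big].
\]
For large $\Lambda$, the last parenthesis is at least $1$ outside $\mathsf B_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:prop}]
\emph{Step 1. A closed system for the strain.} Let $Z_{ij}=\partial_j(\curl\phi)_i=2\epsilon_{ikl}\partial_kE_{lj}$, which we abbreviate as $Z=\mathcal LE$. The curl of \eqref{e:adj} reads
\[
(\partial_t+\nu\Delta)(\curl\phi)_i=-Z_{ij}X_j-2\epsilon_{ikl}E_{lj}\partial_kX_j.
\]
Differentiating this identity, and using $\Delta\phi=-\curl\curl\phi$, we obtain the pointwise bounds
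\begin{equation}\label{e:sys}
|(\partial_t+\nu\Delta)Z|\le C\big(|X||\nabla Z|+|\nabla X||\nabla E|+|\nabla^2X||E|\big),\qquad|\Delta E|\le C|\nabla Z|.
\end{equation}

On $I(1/5)\times\OO_d$ we have
\begin{equation}\label{e:coef}
|\nabla^lX|\le CN^{3/8}d^{-l}\quad(l=0,1,2),\qquad\|\phi\|_{L^2H^4}\le N^C.
\end{equation}
The case $l=0$ is in Lemma \ref{l:global}. For $l=1,2$, rescale a parabolic cylinder of radius $d/2$ to unit size and divide $X$ by $N^{3/8}$. The rescaled field is bounded, and its nonlinearity has the coefficient $\frac12dN^{3/8}\le1$. By \eqref{e:tail} and Lemma \ref{l:local} with $l=-1,\dots,3$, the rescaled $v$ is bounded in $L^\infty H^4\subset L^\infty C^2$ on a smaller cylinder. The bound on $\phi$ follows from Lemma \ref{l:local} with $l=1,2$.

\emph{Step 2. The local terms.} Regard $\chi E$ as a $2\pi$-periodic function, and extend $\rho|_{\mathsf B}$ to a periodic Lipschitz function. Let $\Pi$ be the Fourier multiplier with symbol $\exp(-|j|^4/N^6)$. It is the convolution with $N^{9/2}\mathsf k(N^{3/2}\cdot)$, where $\int\mathsf k=1$ and $\mathsf k$ decays faster than any exponential. Since $\sigma\le N^{3/2}$, every $f\in H^1$ supported in $\supp\chi$ satisfies
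\[
|e^{\sigma\rho}(f-\Pi f)|\le N^{-3/2}\int|\mathsf k(\xi)|\,|\xi|\,e^{C|\xi|}d\xi\;|e^{\sigma\rho}\nabla f|\le CN^{-3/2}|e^{\sigma\rho}\nabla f|.
\]
For $|j|_\infty>N^2$ the symbol is at most $e^{-N^2}$. So \eqref{e:fourier} and Lemma \ref{l:global} give
\[
\|\Pi(\chi E)\|_{L^2(I(1/5);H^1)}\le\Theta_m^{-1/5},
\]
which is much smaller than $e^{-C\sigma}$ for any fixed $C$.

Let $\eta$ be the product of a time cutoff and a space cutoff. We take it supported in the interior of $I(1/5)\times\OO_d$, equal to $1$ on $I(1/4)\times\OO_{2d}$, and with derivatives of order at most two bounded by $N^C$. Put $\mathsf E=\mathcal N(\eta E)$ and $\mathsf Z=\mathcal N(\eta Z)$. On $\mathsf B$ the cutoff depends only on time. Apply the preceding estimates to $f=\chi E$ and to $f=\mathcal L(\chi E)$, which equal $E$ and $Z$ on $\mathsf B_0$. Since $|\nabla\mathcal L(\chi E)|\le C(|\nabla Z|+|\nabla E|+|E|)$ and $\sigma^2N^{-3}=N^{-0.2}$, we get
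\begin{equation}\label{e:loc}
\sigma^3\|1_{\mathsf B_0}\eta E\|_\Phi^2\le CN^{-0.2}\mathsf E+1,\qquad\sigma^3\|1_{\mathsf B_0}\eta Z\|_\Phi^2\le CN^{-0.2}(\mathsf Z+\mathsf E)+1.
\end{equation}

\emph{Step 3. Propagation in the interior.} Let $\rho_*$ be the supremum of $\rho$ on $\OO\setminus\OO_{2d}$, with $\rho_*=0$ on the torus. Wherever a derivative of $\eta$ is nonzero we have $\Phi\le\sigma\rho_*$. By \eqref{e:coef}, all terms containing such derivatives contribute at most $\mathsf R=N^Ce^{2\sigma\rho_*}$.

By density, Lemma \ref{l:carl} applies to $\eta Z$ with $a=1/\nu$ and to $\eta E$ with $a=0$. With \eqref{e:sys}, \eqref{e:coef} and \eqref{e:loc} it gives
\begin{align*}
\mathsf Z&\le CN^{3/4}\big(\sigma^{-1}\mathsf Z+d^{-2}\sigma^{-1}\mathsf E+d^{-4}\sigma^{-3}\mathsf E\big)+CN^{-0.2}(\mathsf Z+\mathsf E)+\mathsf R,\\
\mathsf E&\le C\sigma^{-1}\mathsf Z+CN^{-0.2}\mathsf E+\mathsf R.
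\end{align*}
The first inequality yields $\mathsf Z\le CN^{0.95}\mathsf E+2\mathsf R$, and then the second yields $\mathsf E\le C\mathsf R$. The function $\psi$ is comparable to the distance from the boundary, so $\rho\ge\rho_*+d$ on $\OO_{C_1d}$ for a suitable $C_1$. This also holds on the torus. Therefore
\begin{equation}\label{e:int}
\|E\|_{L^2(I(1/3)\times\OO_{C_1d})}\le N^Ce^{-\sigma d}=N^C\exp(-N^{0.6}).
\end{equation}

\emph{Step 4. The boundary layer.} Integration along the normals to $\partial\OO$ gives
\[
\|\phi\|^2=2|E|^2\le Cd^2|A\phi|^2+C\|E\|^2_{L^2(\OO_{C_1d})}.
\]
Testing \eqref{e:adj} with $A\phi$ gives $-\frac d{dt}\|\phi\|^2+\nu|A\phi|^2\le C\|\phi\|^2$. For large $N$ it follows that
\[
-\frac d{dt}\|\phi\|^2+cd^{-2}\|\phi\|^2\le Cd^{-2}\|E\|^2_{L^2(\OO_{C_1d})}.
\]
Integrate over $I(1/3)$ and use $\tau d^{-2}=N^{0.6}$. By \eqref{e:int} and \eqref{e:basic},
\[
|\phi(0)|\le C\|\phi(\tau/3)\|\le N^C\exp(-cN^{0.6})\le\e_m^2.\qedhere
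\]
\end{proof}

\subsection{Proof of Lemma \ref{l:gauss}}\label{ss:gauss}
(1) An interval of length $\delta$ contains a dyadic interval of length $\delta'\ge\delta/4$. On a given dyadic interval, the oscillation is below $(4\delta')^{0.53}$ with probability at most $C\exp(-c\,\delta'^{-0.06})$. Summing over all dyadic intervals of length at most $\lambda^{-1}$ gives a probability less than $\lambda^{-1}$.

(2) The processes $\mu_k^{1/2}z_k(\cdot/\mu_k)$ and $\mu_k^{3/2}\zeta_k(\cdot/\mu_k)$ are continuous, stationary and Gaussian, and their laws do not depend on $k$ or $m$. By Fernique's theorem and a union bound, (2) fails with probability at most $CJ\mu_Je^{-c\Theta^2}\le\lambda^{-1}$.

(3) Let $\delta=N^{-3/2}$ and $\bar\mu_k=\mu_k/\lambda^2=\nu e^{2k\delta}$. For $c\in\R^J$ put $f(y)=\sum_kc_k/(\bar\mu_k^2+y^2)$. Plancherel's formula gives
\[
\E\Big|\sum_kc_k\Xi_k(t)\Big|^2=\frac1{2\pi}\int_\R|e^{iy}-1|^4f(y)^2dy.
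\]
Put $\tilde c_k=c_k/(2\bar\mu_k^{3/2})$. We use the identities
\[
\int_\R\frac{dy}{(a^2+y^2)(b^2+y^2)}=\frac\pi{ab(a+b)},\qquad\sech t=\frac12\int_\R e^{ity}\sech\frac{\pi y}2\,dy.
\]
They give
\[
\frac1{2\pi}\int f^2dy=\sum_{j,k}\tilde c_j\tilde c_k\sech((j-k)\delta)=\frac12\int\Big|\sum_k\tilde c_ke^{ik\delta y}\Big|^2\sech\frac{\pi y}2\,dy\ge e^{-\pi^2/(2\delta)}|\tilde c|^2.
\]
The last step is Parseval's identity on $|y|\le\pi/\delta$. Thus $\int f^2\ge\Theta^{-C}|c|^2$.

On the other hand $f(y)^2\le CJ|c|^2(1+y^2)^{-2}$. So the set where $|e^{iy}-1|\le\eta$ contributes at most $CJ\eta|c|^2$ to $\int f^2$. Taking for $\eta$ a large negative power of $\Theta$, we obtain
\begin{equation}\label{e:gram}
|c|^2\lesssim\E\Big|\sum_kc_k\Xi_k(t)\Big|^2.
\end{equation}

For a window $I$, let $\mathsf e_I$ be the operator norm of the matrix with entries $|I|^{-1}\int_I(\Xi_j\Xi_k-\E\,\Xi_j\Xi_k)\,dt$. The kernels of the $\zeta_k$ show that $|\E\,\Xi_j(0)\Xi_k(t)|\lesssim e^{-\nu\lambda^2|t|/2}$. By Wick's formula, $\E\,\mathsf e_I^2\lesssim(\lambda^2|I|)^{-1}\lesssim\lambda^{-1}$. By Markov's inequality, $\sum_I|I|\,\mathsf e_I\le\lambda^{-1/3}$ outside an event of probability $O(\lambda^{-1/6})$. Summing \eqref{e:gram} over the windows now gives (3). \qed

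\subsection{Proof of some technical lemmas}\label{ss:tech}

\begin{proof}[Proof of Lemma \ref{l:global}]
We use the mild formulation for $v$. By \eqref{e:B}, $|A^{5/8}v(t)|\le Ct^{-1/8}$. Hence
\[
|B(X,X)|\le\|X\|_{L^{12}}\|\nabla X\|_{L^{12/5}}\le Ct^{-1/4}.
\]
This gives $|A^{7/8}v(t)|\le Ct^{-3/8}$, and therefore the same bound for $X$ in $L^\infty\cap W^{1,3}$. Since $\alpha<1/2$, it also gives a bound for $v$ in $C^\alpha V$ away from $t=0$. By \eqref{e:holder}, the right-hand side $-\nu Aw-B(X,X)$ is then bounded in $C^\alpha H$ there.

Maximal H\"older regularity for analytic semigroups \cite[Section 4.3]{Lu}, applied after a cutoff in time, bounds $v'$ and $Av$ in $C^\alpha(I(r);H)$. Each step loses a fixed power of $\tau$. For $\phi$, start from \eqref{e:basic} and repeat the same steps backwards in time, with $2\proj(EX)$ as the right-hand side.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:local}]
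The field $\curl u$ is bounded in $L^\infty H^{-1}$ and solves a heat equation with right-hand side $\curl f\in L^2H^{l-1}$. Interior parabolic estimates bound it in $L^\infty H^l\cap L^2H^{l+1}$ on an intermediate cylinder. Interior elliptic estimates for $-\Delta u=\curl\curl u$, at each fixed time, then give the claim. The finitely many cutoffs cost a power of $\delta^{-1}$.
\end{proof}

\end{document}
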